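\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Aut}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VC}{\mathrm{VC}}
\newcommand{\RTD}{\mathrm{RTD}}
\newcommand{\NCTD}{\mathrm{NCTD}}
\newcommand{\TDmin}{\mathrm{TD}_{\min}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Teaching dimension can be nearly quadratic\\ in the VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simon and Zilles asked whether the recursive teaching dimension of a finite concept class is at most linear in its
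VC-dimension. Kirkpatrick, Simon, and Zilles raised the same question for the non-clashing teaching dimension, which is
never larger. We answer both questions in the negative: There are finite classes of VC-dimension at most $d$ for which both
parameters are $\Omega(d^2/\log^3 d)$. This matches the upper bound $O(d^2)$ of Hu, Wu, Li, and Wang up to a
polylogarithmic factor. The lower bound holds even for a fractional relaxation, which we take from the theory of weak
guidance systems in graphs.
\end{abstract}

\section{Introduction}

How many well-chosen examples does it take to identify a member of a set system of small VC-dimension?
We work in the following setting.
\begin{itemize}
\item A \emph{concept class} is a non-empty system $\CC$ of subsets, called \emph{concepts}, of a finite set $X$.
\item A teacher who knows a concept $C\in\CC$ selects a few points of $X$ and reveals which of them belong to $C$.
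\item From this information, a learner who knows $\CC$ has to recover $C$.
\end{itemize}
A set $S\subseteq X$ is \emph{shattered} by $\CC$ if $\{C\cap S:C\in\CC\}=2^S$, and the \emph{VC-dimension} $\VC(\CC)$ is
the maximum size of a shattered set. The number of \emph{random} examples needed to learn a concept approximately is
proportional to $\VC(\CC)$, and one would hope that a helpful teacher can get by with $O(\VC(\CC))$ examples as well.

In the basic model~\cite{gk}, the teacher presents a \emph{teaching set} for $C$, that is, a set intersecting the symmetric
difference $C\sd C'$ for every other concept $C'\in\CC$. Some concepts may have only large teaching sets.

\begin{example}\label{ex-star}
The class consisting of the empty set and all singletons has VC-dimension one, but the only teaching set for the empty set
is $X$. On the other hand, each singleton is a teaching set for itself.
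\end{example}

It is therefore natural to deal with the easy concepts first. Let $\TDmin(\CC)$ be the minimum size of a teaching set for
any concept of $\CC$. The \emph{recursive teaching dimension} $\RTD(\CC)$, introduced by Zilles et al.~\cite{zlhz}, is the
maximum of $\TDmin(\CC')$ over all non-empty subclasses $\CC'\subseteq\CC$ (see~\cite{dfsz} for this form of the definition).
In 2015, Simon and Zilles~\cite{sz} posed the problem of whether $\RTD(\CC)=O(\VC(\CC))$.
For classes of VC-dimension $d$, Moran et al.~\cite{mswy} proved the bound $O(d2^d\log\log|\CC|)$, and Chen, Cheng, and
Tang~\cite{cct} improved it to $O(d2^d)$. The best known bound is quadratic.

\begin{theorem}[Hu, Wu, Li, and Wang~\cite{hwlw}]\label{thm-upper}
Every concept class $\CC$ satisfies $\RTD(\CC)=O(\VC(\CC)^2)$.
\end{theorem}

From below, Chen, Cheng, and Tang~\cite{cct} found classes with $\RTD(\CC)=\tfrac53\VC(\CC)$, and no superlinear lower bound
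has been known. Compton, Pabbaraju, and Zhivotovskiy~\cite{cpz} proved lower bounds for the greedy algorithms behind the
upper bounds, but these do not apply to optimal teaching sets.

One can help the teacher further by allowing either of two concepts to take care of telling them apart.

\begin{definition}
A function $\theta:\CC\to 2^X$ is a \emph{non-clashing map} if all distinct $C,C'\in\CC$ satisfy the following condition:
\begin{itemize}
\item[($\star$)] At least one of the sets $\theta(C)$ and $\theta(C')$ intersects $C\sd C'$.
\end{itemize}
The \emph{order} of $\theta$ is $\max_{C\in\CC}|\theta(C)|$, and the \emph{non-clashing teaching dimension} $\NCTD(\CC)$ is
the minimum order of a non-clashing map.
\end{definition}

This condition appears in the work of Kuzmin and Warmuth~\cite{kw} on sample compression. By repeatedly removing a concept
with a smallest teaching set, we see that $\NCTD(\CC)\le\RTD(\CC)$. In fact, Kirkpatrick, Simon, and Zilles~\cite{ksz} proved
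that $\NCTD(\CC)$ is the optimal number of examples over all teaching models that are collusion-free in the sense of Goldman
and Mathias~\cite{gm}. They proposed it as a better candidate for a linear bound, and noted that no class with
$\NCTD(\CC)>\VC(\CC)$ was known to them. So the question is:
\textbf{Can every concept class be taught, without collusion, using a number of examples linear in its VC-dimension?}

We prove that it cannot, and that Theorem~\ref{thm-upper} is close to the truth in both models.

\begin{theorem}\label{thm-main}
There exists $\gamma>0$ such that for every sufficiently large integer $d$, some concept class $\CC$ of VC-dimension at most
$d$ satisfies
$$\NCTD(\CC)\ge \gamma\frac{d^2}{\log^3 d}\qquad\text{and}\qquad \TDmin(\CC)\ge \gamma\frac{d^2}{\log^3 d}.$$
\end{theorem}

\begin{corollary}
The maximum of $\RTD(\CC)$ over all concept classes of VC-dimension at most $d$ is $d^{2-o(1)}$, and so is the maximum of
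$\NCTD(\CC)$.
\end{corollary}

Let us point out that a recent preprint of Liu and Li~\cite{ll} claims that $\NCTD(\CC)\le\VC(\CC)$ for all finite classes.
Theorem~\ref{thm-main} contradicts this claim.

Our starting point is the work of Dvo\v{r}\'ak~\cite{dvorak} on \emph{weak guidance systems}. There, each vertex of a graph
stores a few of its neighbors, so that for any two nearby non-adjacent vertices, at least one of them stores the first step
of a shortest path to the other. Dvo\v{r}\'ak relaxes this two-sided requirement to a linear program, and obtains lower bounds
from its dual, by exhibiting many pairs of vertices such that each stored neighbor is useful for only a few of them.
Condition ($\star$) is the same requirement, with symmetric differences in place of the sets of first steps, and we use the
same kind of dual solution. Most of our work goes into building such a solution while keeping the VC-dimension small.
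The argument has the following parts.
\begin{itemize}
\item In Section~\ref{sec-basic}, we carry the relaxation over to teaching and describe the dual solutions, which are
regular graphs that we call certificates.
\item In Section~\ref{sec-transfer}, we show that a suitable finite automaton over an alphabet of size $\tau$ gives a concept
class with a $\tau$-regular certificate, whose VC-dimension can be read off the automaton. The main tool is the existence
of finite groups without short coset cycles, due to Otto~\cite{otto}.
\item In Section~\ref{sec-random}, we define a random automaton and establish its pseudorandom properties.
\item In Section~\ref{sec-dim}, we use these properties to bound the VC-dimension and finish the proof of
Theorem~\ref{thm-main}.
\end{itemize}

\section{Fractional teaching and certificates}\label{sec-basic}

The following example makes the relationship to~\cite{dvorak} explicit; it is not needed for the proof.

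\begin{example}
Given $\CC$, form a bipartite graph with one side $X\times\{0,1\}$ and the other side consisting of vertices $u_C$ and $v_C$
for $C\in\CC$. Join $u_C$ to the labeled points that agree with $C$, and $v_C$ to those that disagree with $C$.
The common neighbors of $u_C$ and $v_{C'}$ correspond to the points of $C\sd C'$. Hence, if this graph has a weak
$2$-guidance system of maximum outdegree $c$, then the points stored by $u_C$ and $v_C$ define a non-clashing map of order at
most $2c$.
\end{example}

In analogy with the fractional guidance systems of~\cite{dvorak}, a \emph{fractional non-clashing map} is a function
$p:\CC\times X\to\mathbb{R}_{\ge0}$ such that
\begin{equation}\label{eq-frac}
\sum_{x\in C\sd C'}p(C,x)+\sum_{x\in C\sd C'}p(C',x)\ge 1
\end{equation}
for all distinct $C,C'\in\CC$. Its \emph{order} is $\max_{C\in\CC}\sum_{x\in X}p(C,x)$. The indicator function of a
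non-clashing map is a fractional non-clashing map of the same order.

\begin{definition}
Let $\tau$ be a positive integer. A \emph{$\tau$-certificate} for $\CC$ is a finite $\tau$-regular graph $H$ together with a
surjection $g\mapsto C_g$ from $V(H)$ to $\CC$ such that for every vertex $g$, the $\tau$ sets $C_g\sd C_{g'}$ for the
neighbors $g'$ of $g$ are non-empty and pairwise disjoint.
\end{definition}

The next lemma is the counterpart of the dual bound from~\cite[Section~6]{dvorak}, with unit weights on the edges of $H$.
For pairs of concepts that differ in a single point, the same counting appears in~\cite{ksz}.

\begin{lemma}\label{lemma-cert}
If $\CC$ has a $\tau$-certificate, then $\TDmin(\CC)\ge\tau$, and every fractional non-clashing map for $\CC$ has order at
least $\tau/2$. In particular, $\NCTD(\CC)\ge\tau/2$.
\end{lemma}
\begin{proof}
A teaching set for $C_g$ must intersect $\tau$ pairwise disjoint sets, which gives the first claim. Let $p$ be a fractional
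non-clashing map of order $c$. Summing (\ref{eq-frac}) over the edges of $H$ and using the disjointness, we get
$$\frac{\tau}{2}|V(H)|\le\sum_{g\in V(H)}\ \sum_{g':gg'\in E(H)}\ \sum_{x\in C_g\sd C_{g'}}p(C_g,x)\le c|V(H)|.\qedhere$$
\end{proof}

Without the finiteness requirement, it would be easy to find certificates.

\begin{example}\label{ex-tree}
Let $H$ be the infinite $\tau$-regular tree with a root $c$, let $X=E(H)$, and let $C_g$ be the edge set of the path from $c$
to $g$. This system has VC-dimension one, and each set $C_g\sd C_{g'}$ for $gg'\in E(H)$ consists just of the edge $gg'$.
\end{example}

Any finite subtree has leaves, and they are easy to teach. We need a tree-like example that can be closed up to a finite one
without creating large shattered sets. Let us remark that Brukhim et al.~\cite{bcdmy} faced a similar issue in multiclass
learning, and also resolved it by a group-theoretic construction, that of Januszkiewicz and \'Swi\k{a}tkowski~\cite{js}.

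\section{Concept classes from automata}\label{sec-transfer}

An \emph{automaton} over a finite alphabet $\Sigma$ consists of a finite set $Y$ of \emph{states} and a partial function
$(y,\sigma)\mapsto y\sigma$ from $Y\times\Sigma$ to $Y$. A letter $\sigma$ is \emph{forbidden} at $y$ if $y\sigma$ is
undefined, and it is a \emph{loop} at $y$ if $y\sigma=y$. We extend the notation to words by reading them from left to right,
and say that $y$ \emph{survives} a word $w$ if $yw$ is defined. Let $Y_w$ be the set of states that survive $w$.
The \emph{dimension} of the automaton is the VC-dimension of the system $\{Y_w:w\in\Sigma^*\}$.

\begin{definition}
For an integer $h\ge2$, an automaton is \emph{$h$-admissible} if
\begin{itemize}
\item[(A1)] for every letter $\sigma$, the map $y\mapsto y\sigma$ is injective on its domain,
\item[(A2)] at most one letter is forbidden at each state, and each letter is forbidden at some state, and
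\item[(A3)] whenever a word is read from any state, the state changes at most $h$ times.
\end{itemize}
\end{definition}

This section is devoted to the proof of the following theorem.

\begin{theorem}\label{thm-transfer}
If there exists an $h$-admissible automaton of dimension $d_0$ over an alphabet of size $\tau\ge1$, then there exists a
concept class with a $\tau$-certificate and VC-dimension less than $100(d_0+\lceil\log_2h\rceil)$.
\end{theorem}

The certificate will be a Cayley graph. A \emph{$\Sigma$-group} is a group $\Gamma$ generated by the elements of $\Sigma$,
which are pairwise distinct and have order two in $\Gamma$. Its \emph{Cayley graph} has vertex set $\Gamma$ and, for each
$g\in\Gamma$ and $\sigma\in\Sigma$, an edge $\{g,g\sigma\}$ with label $\sigma$. For $\alpha\subseteq\Sigma$, let
$\Gamma[\alpha]$ be the subgroup generated by $\alpha$. An \emph{$\alpha$-coset} is a set of the form $g\Gamma[\alpha]$, and a
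\emph{coset} is an $\alpha$-coset for some $\alpha\subseteq\Sigma$. Note that every coset induces a connected subgraph of the
Cayley graph, and that every edge is a coset.

A \emph{coset cycle} of length $n\ge2$ is a sequence $(g_i,\alpha_i)_{i\in\mathbb{Z}_n}$, where $g_i\in\Gamma$ and
$\alpha_i\subseteq\Sigma$, such that for every $i\in\mathbb{Z}_n$,
$$g_{i+1}\in g_i\Gamma[\alpha_i]\qquad\text{and}\qquad
g_i\Gamma[\alpha_{i-1}\cap\alpha_i]\cap g_{i+1}\Gamma[\alpha_i\cap\alpha_{i+1}]=\emptyset.$$
A $\Sigma$-group is \emph{$N$-acyclic} if it has no coset cycle of length at most $N$.

\begin{theorem}[Otto~\cite{otto}, see also~\cite{otto2}]\label{thm-otto}
For every finite set $\Sigma$ and every integer $N\ge2$, there exists a finite $N$-acyclic $\Sigma$-group.
\end{theorem}

We also need the classical characterization of systems of subtrees. A set system has the \emph{Helly property} if the members
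of every pairwise intersecting subsystem have a common element. A graph is \emph{chordal} if it has no induced cycle of length
at least four.

\begin{theorem}[Duchet~\cite{duchet}, Flament~\cite{flament}, Slater~\cite{slater}]\label{thm-hypertree}
Let $\FF$ be a system of non-empty subsets of a finite set $V$. If $\FF$ has the Helly property and its intersection graph is
chordal, then there exists a tree with vertex set $V$ in which every member of $\FF$ induces a connected subgraph.
\end{theorem}

The link between coset acyclicity and tree-like hypergraphs goes back to~\cite{otto}. We use it in the following form.

\begin{lemma}\label{lemma-spanning}
Let $N\ge3$, and let $\Gamma$ be a finite $N$-acyclic $\Sigma$-group with Cayley graph $H$.
\begin{itemize}
\item[(a)] Every edge of $H$ with both ends in the same $\alpha$-coset has its label in $\alpha$.
\item[(b)] For every system $\FF$ of at most $N$ cosets, $H$ has a spanning tree in which every member of $\FF$ induces a
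connected subgraph.
\end{itemize}
\end{lemma}
\begin{proof}
If $g\in(\Gamma[\alpha]\cap\Gamma[\beta])\setminus\Gamma[\alpha\cap\beta]$, then $(1,\alpha),(g,\beta)$ is a coset cycle of
length two. Hence $\Gamma[\alpha]\cap\Gamma[\beta]=\Gamma[\alpha\cap\beta]$ for all $\alpha,\beta\subseteq\Sigma$. Taking
$\beta=\{\sigma\}$ gives (a). Moreover, a non-empty intersection of an $\alpha$-coset and a $\beta$-coset is an
$(\alpha\cap\beta)$-coset.

Let $3\le n\le N$, and let $(A_i)_{i\in\mathbb{Z}_n}$ be cosets such that any two consecutive ones intersect. Say that $A_i$ is
an $\alpha_i$-coset, and choose $g_i\in A_{i-1}\cap A_i$. Then $g_{i+1}\in g_i\Gamma[\alpha_i]$ and
$g_i\Gamma[\alpha_{i-1}\cap\alpha_i]=A_{i-1}\cap A_i$. Since we do not have a coset cycle,
$A_{i-1}\cap A_i\cap A_{i+1}\neq\emptyset$ for some $i$. It follows that the intersection graph of $\FF$ is chordal, and that
any three pairwise intersecting cosets have a common element. The latter implies the Helly property by induction: In a pairwise
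intersecting system of cosets, we can replace two members by their intersection, and the system remains pairwise intersecting.

Let the \emph{weight} of a pair of elements of $\Gamma$ be the number of members of $\FF$ containing both of them.
The total weight of the edges of a tree $T$ with vertex set $\Gamma$ is
$$\sum_{A\in\FF}|E(T[A])|\le\sum_{A\in\FF}(|A|-1),$$
with equality exactly when all the subgraphs $T[A]$ are connected. By Theorem~\ref{thm-hypertree}, equality is attained.
Among the trees attaining it, choose $T$ with as many edges in $H$ as possible. Suppose that an edge $e$ of $T$ does not belong
to $H$, and let $A$ be the intersection of all members of $\FF$ containing $e$ (or $A=\Gamma$ if there are none). Then $A$ is a
coset, so $H[A]$ is connected, and some edge $e'$ of $H[A]$ joins the two components of $T-e$. The weight of $e'$ is at least
the weight of $e$, and thus $T-e+e'$ contradicts the choice of $T$. Hence $T\subseteq H$.
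\end{proof}

For the remainder of the section, fix an $h$-admissible automaton of dimension $d_0$ over an alphabet $\Sigma$ of size $\tau$.
Note that $d_0\ge1$ by (A2). Let
$$s=100(d_0+\lceil\log_2h\rceil)\qquad\text{and}\qquad N=(2h+1)(s2^s+\tau+1)+\tau,$$
and let $H$ be the Cayley graph of a finite $N$-acyclic $\Sigma$-group $\Gamma$. The \emph{label} of a walk in $H$ is the word
formed by the labels of its edges. Paths have no repeated vertices, and may have length zero. We let $X=\Gamma\times Y$,
$$C_g=\{(c,y)\in X:\text{$y$ survives the label of some path from $c$ to $g$ in $H$}\},$$
and $\CC=\{C_g:g\in\Gamma\}$. For a spanning tree $T$ of $H$, let $w_T(c,g)$ be the label of the path from $c$ to $g$ in $T$.
The key property of $\CC$ is that any bounded part of it is described by a single tree.

\begin{lemma}\label{lemma-local}
Let $\PP\subseteq X\times\Gamma$ and $F\subseteq E(H)$ satisfy $(2h+1)|\PP|+|F|\le N$. Then $H$ has a spanning tree $T$
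containing $F$ such that for every $((c,y),g)\in\PP$, we have $(c,y)\in C_g$ if and only if $y$ survives $w_T(c,g)$.
\end{lemma}
\begin{proof}
For each $((c,y),g)\in\PP$ with $(c,y)\in C_g$, fix a path $P$ from $c$ to $g$ whose label $y$ survives. Write
$P=Q_0e_1Q_1\ldots e_kQ_k$, where $e_1,\ldots,e_k$ are the edges at which the state changes as we read the label from $y$.
By (A3), $k\le h$. Let $y_i$ be the state along $Q_i$, let $\alpha_i$ be the set of loops at $y_i$, and let $A_i$ be the
$\alpha_i$-coset containing $Q_i$. Apply Lemma~\ref{lemma-spanning}(b) to the system consisting of $F$ and of the cosets
$A_0,\ldots,A_k,e_1,\ldots,e_k$ for all these pairs. This gives a spanning tree $T$ containing $F$ and all the edges $e_i$.

If $y$ survives $w_T(c,g)$, then $(c,y)\in C_g$ by definition. Conversely, suppose that $((c,y),g)\in\PP$ and $(c,y)\in C_g$,
and use the notation above. Let $Q'_i$ be the path in $T$ with the same ends as $Q_i$. It is contained in $A_i$, and by
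Lemma~\ref{lemma-spanning}(a), all its labels belong to $\alpha_i$. Hence $y$ survives the label of the walk
$P'=Q'_0e_1Q'_1\ldots e_kQ'_k$.

It remains to show that $P'$ is a path. Since $T$ is a tree, it suffices to check that no two consecutive edges of $P'$
coincide. The label $\sigma_i$ of $e_i$ satisfies $y_{i-1}\sigma_i=y_i\neq y_{i-1}$. Thus $\sigma_i\notin\alpha_{i-1}$, and by
(A1) also $\sigma_i\notin\alpha_i$. So $e_i$ belongs to neither $Q'_{i-1}$ nor $Q'_i$. Finally, $e_i\neq e_{i+1}$, as these are
different edges of the path $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-transfer}]
We first show that $H$ with the map $g\mapsto C_g$ is a $\tau$-certificate for $\CC$. Consider an edge $e=\{g,g\sigma\}$, and
let $y$ be a state at which $\sigma$ is forbidden. The path of length zero shows that $(g,y)\in C_g$. Lemma~\ref{lemma-local}
applied with $F=\{e\}$ and $\PP=\{((g,y),g\sigma)\}$ shows that $(g,y)\notin C_{g\sigma}$. Hence $C_g\neq C_{g\sigma}$.

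Next, fix $g\in\Gamma$ and $x=(c,y)\in X$. Apply Lemma~\ref{lemma-local} with $F$ consisting of the edges incident with $g$,
and with $\PP$ consisting of the pairs $(x,g')$, where $g'$ is $g$ or its neighbor. Root the resulting tree at $c$. Every
neighbor of $g$ in $H$ is the parent or a child of $g$. If $x\notin C_g$, then $x\notin C_{g'}$ for all children $g'$.
If $x\in C_g$, then $x$ belongs to the concept of the parent (if there is one), and by (A2), to the concepts of all children
but at most one. In both cases, $x\in C_g\sd C_{g'}$ for at most one neighbor $g'$ of $g$, as required.

Suppose now for a contradiction that $\CC$ shatters a set $S=\{(c_1,y_1),\ldots,(c_s,y_s)\}$ of size $s$. Choose a set
$Z\subseteq\Gamma$ of size $2^s$ such that the sets $C_g\cap S$ for $g\in Z$ are pairwise distinct, and let $T$ be the tree
given by Lemma~\ref{lemma-local} for $\PP=S\times Z$ and $F=\emptyset$. The \emph{profile} of a vertex $q$ is the $s$-tuple whose
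$j$-th entry is the state $y_jw_T(c_j,q)$, or the symbol $\bot$ if this is undefined.

Let $T_0$ be the union of the $s$ paths in $T$ from $c_1$ to $c_1,\ldots,c_s$, and let $Q$ be one of these paths. If we start at
the vertex of $Q$ nearest to $c_j$ in $T$ and move along $Q$ in either direction, then by (A3), the $j$-th entry of the profile
changes at most $h+1$ times. Therefore, the vertices of $T_0$ have at most $s(2s(h+1)+1)\le4s^2h$ distinct profiles.

For $g\in Z$, let $q$ be the vertex of $T_0$ nearest to $g$ in $T$. The path in $T$ from each $c_j$ to $g$ passes through $q$.
Hence $(c_j,y_j)\in C_g$ exactly when the $j$-th entry of the profile of $q$ is a state surviving $w_T(q,g)$. By the
Sauer--Shelah lemma~\cite{sauer,shelah}, each profile gives rise to at most $(es/d_0)^{d_0}\le(100e)^{s/100}\le2^{s/10}$
sets $C_g\cap S$. Since $s\ge100$ and $h\le2^{s/100}$, we obtain
$$2^s\le4s^2h\cdot2^{s/10}\le2^{s/2}\cdot2^{s/100}\cdot2^{s/10}<2^s,$$
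a contradiction.
\end{proof}

\section{A random automaton}\label{sec-random}

Let us first explain the idea informally. We use $L$ levels with $K$ letters each. A state ignores the letters of lower
levels, and a letter of a higher level promotes it to that level. After reading many letters of its own level, a state stops
changing and forbids one of these letters. Such states contribute about $K$ to the dimension, and we must prevent these
contributions from adding up over the levels. To this end, a promoted state first goes through a long period in which it forbids
random letters. As a result, slightly more than $K$ states from the low levels can jointly survive only a few words formed by
letters of the higher levels.

Let $K$ be a sufficiently large integer, write $[n]=\{1,\ldots,n\}$, and set
$$M=K^7,\qquad D=M^{200},\qquad \rho=K^3,\qquad L=\lceil48K\ln M\rceil.$$
Note that $L^3\rho<M$. The alphabet is $\Sigma=[L]\times[K]$, and the \emph{level} of the letter $(\ell,i)$ is $\ell$.

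The states are also divided into levels, and each level is divided into \emph{blocks}. There is a single state of level $0$,
forming a block by itself. For $\ell=1,\ldots,L$ and for each state $y$ of level less than $\ell$, there is a block
$B=(\ell,y)$ of level $\ell$, consisting of
\begin{itemize}
\item the \emph{active} states $(B,t,a)$ for $t\in[\rho-1]$ and $a\in[D]$, whose \emph{age} is $t$, and
\item the \emph{settled} states $(B,\rho,a,j)$ for $a\in[D]$ and $j\in[K]$, whose age is $\rho$.
\end{itemize}
Each block has at most $\rho DK<D^2$ states. By induction on the level, the set $Y$ of all states satisfies $|Y|\le D^{2L}$.
In particular, there are at most $D^{2L}$ blocks.

For each block $B$ of positive level, each $t\in[\rho-1]$, and each $i\in[K]$, choose a permutation $\pi_{B,t,i}$ of $[D]$.
We define an auxiliary automaton $\Aut_0$, in which the letter $\sigma=(\ell,i)$ acts on a state $y$ as follows.
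\begin{itemize}
\item[(i)] If $y$ has level greater than $\ell$, then $y\sigma=y$.
\item[(ii)] If $y$ has level less than $\ell$, then $y\sigma=((\ell,y),1,i)$.
\item[(iii)] If $y=(B,t,a)$ is an active state of level $\ell$, then let $a'=\pi_{B,t,i}(a)$. We set $y\sigma=(B,t+1,a')$ if
$t+1<\rho$, and $y\sigma=(B,\rho,a',i)$ if $t+1=\rho$.
\item[(iv)] If $y=(B,\rho,a,j)$ is a settled state of level $\ell$, then $\sigma$ is forbidden at $y$ if $i=j$, and $y\sigma=y$
otherwise.
\end{itemize}
The pairs $(y,\sigma)$ from (iii) are called \emph{steps}, and the step $(y,\sigma)$ \emph{enters} the state $y\sigma$.
Finally, for each active state $y$, say of level $\ell$, choose $f(y)\in[K]$. The automaton $\Aut$ is obtained from $\Aut_0$ by
forbidding the letter $(\ell,f(y))$ at each such state $y$.

\begin{observation}\label{obs-adm}
For any choice of the permutations and of $f$, the automaton $\Aut_0$ satisfies (A1), and $\Aut$ is $L\rho$-admissible.
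\end{observation}
\begin{proof}
Fix a letter $(\ell,i)$. Each of the four rules is injective, and their images are disjoint: Rule (i) produces states of level
greater than $\ell$, and the others produce states of level $\ell$. Among those, (ii) produces states of age one, (iii) produces
older active states and settled states with last entry $i$, and (iv) produces settled states with last entry different from $i$.
This gives (A1). Condition (A2) holds for $\Aut$ by the construction, since every letter is forbidden at some settled state.
Each change of the state increases the level, or keeps the level and increases the age, which gives (A3).
\end{proof}

In particular, distinct states that survive the same word end up in distinct states. Unless stated otherwise, survival refers
to $\Aut$. We \emph{read} a word $v\in[K]^*$ \emph{at level $\ell$} by replacing each of its letters $i$ by $(\ell,i)$.
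A word over $\Sigma$ is \emph{sorted} if the levels of its letters are non-decreasing. We write a sorted word as
$w=(w_1,\ldots,w_L)$, where the \emph{part} $w_\ell\in[K]^*$ is read at level $\ell$. It is \emph{short} if all its parts have
length at most $\rho$.

\begin{observation}\label{obs-sorted}
For every word $w'\in\Sigma^*$, there is a sorted word $w$ with $Y_w=Y_{w'}$. Moreover, if a state survives a sorted word $w$,
then it also survives the short word obtained by keeping only the first $\rho$ letters of each part of $w$.
\end{observation}
\begin{proof}
After a letter of level $\ell$ has been read, the state has level at least $\ell$. Hence all later letters of smaller levels are
loops, and can be deleted. After $\rho$ consecutive letters of level $\ell$ have been read, the state is settled or has level
greater than $\ell$. Hence, if the state survives the remaining letters of this level, then they are loops.
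\end{proof}

We will choose the permutations and $f$ at random. The number of chances that $f$ has to stop a set of states depends on the
number of \emph{distinct} steps they make, and this number can be small when the words are repetitive. We control this by a
variant of the Lempel--Ziv complexity~\cite{lz}.

A \emph{list} is a finite sequence of possibly empty words over $[K]$, called its \emph{segments}, of total length less than $M$.
We order the positions of a list as in the concatenation of its segments. An \emph{interval} is a non-empty set of consecutive
positions within one segment. An interval is \emph{new} if no interval spelling the same word ends at an earlier position.
The \emph{complexity} of a list is the maximum number of pairwise disjoint new intervals.

\begin{lemma}\label{lemma-count}
The number of lists with $p$ segments and complexity at most $z$ is at most $M^{4(z+p)}$.
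\end{lemma}
\begin{proof}
Cut each segment into pieces from left to right, always removing the shortest new prefix of what remains, or all that remains
if it has no new prefix. There are at most $z+p$ pieces. If we delete the last letter of a piece, the result is empty or is not
new. Thus, given all preceding letters, a piece is determined by its length, its last letter, and the position where an earlier
copy of the rest of the piece starts. (The copy may overlap the piece, in which case we recover the letters one by one.)
Padding by empty pieces, we get at most $M^{3(z+p)}$ possibilities for the pieces, and there are at most $M^p$ possibilities for
the lengths of the segments.
\end{proof}

A \emph{track} for a non-empty word $v\in[K]^*$ is a walk in $\Aut_0$ that reads $v$ at some level and consists only of steps.
Since the age increases along a track, it visits each state at most once. Given a collection of tracks, a step is \emph{used} if
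it belongs to one of them. A state is a \emph{junction} if
\begin{itemize}
\item it is entered by two distinct used steps, or
\item it is entered by a used step, and it is the first state of one of the tracks.
\end{itemize}

\begin{lemma}\label{lemma-tracks}
Consider a list of complexity $z$. Suppose that $L$ tracks are given for each of its non-empty segments, and that at each
position of the segment, these tracks make $L$ distinct steps. Suppose moreover that every state lies on at most $2L$ of all the
tracks, counted with multiplicity. If there are $E$ distinct used steps and $J$ junctions, then
$$Lz\le E+2LJ.$$
\end{lemma}
\begin{proof}
Fix $z$ pairwise disjoint new intervals, and consider the $Lz$ pairs $(I,P)$, where $I$ is one of these intervals and $P$ is
one of the tracks given for the segment containing $I$. The \emph{interior} of $(I,P)$ consists of the states that $P$ visits
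between two steps made at positions of $I$. For a fixed track $P$, the interiors are pairwise disjoint. Hence at most $2LJ$
pairs have a junction in their interior. Call the other pairs \emph{clean}.

Let $(I,P)$ be clean, and let $e$ be the step made by $P$ at the last position of $I$. We claim that no track makes the step $e$
at an earlier position of the list. Suppose that a track $P'$ does, and follow both $P$ and $P'$ backwards from $e$. Each state
$y$ in the interior of $(I,P)$ is entered by a step of $P$ and is not a junction. So when we reach $y$, the track $P'$ cannot
start there, and it enters $y$ by the same step as $P$. Consequently, $P'$ reads the word spelled by $I$ on an interval that ends
earlier. This is impossible, since $I$ is new.

It follows that clean pairs with different intervals have different last steps. Clean pairs with the same interval have
different last steps by the assumptions. Hence there are at most $E$ clean pairs.
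\end{proof}

For a tuple $\mathbf{w}=(w^1,\ldots,w^L)$ of short words and for $0\le\ell\le L$, let $\Lambda_\ell(\mathbf{w})$ be the list of
the parts $w^j_k$ for $j\in[L]$ and $k>\ell$, in the lexicographic order of $(j,k)$, with the first letter of each non-empty part
deleted. This list has at most $L^2$ segments. To recover the parts from it, we only need their first letters or the information
that they are empty. Hence Lemma~\ref{lemma-count} gives the following bound.

\begin{observation}\label{obs-count}
For fixed $\ell$ and $z$, the tuples $\mathbf{w}$ such that $\Lambda_\ell(\mathbf{w})$ has complexity at most $z$ give at most
$M^{4z+5L^2}$ possibilities for the array $(w^j_k:j\in[L],k>\ell)$.
\end{observation}

We now describe the configurations that we want to exclude. A \emph{test} is a sequence of at most $L$ pairs $(U,w)$, where $U$
is a set of $L$ states and $w$ is a short word, together with a \emph{marked list}, and it must be of one of the following two
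types. We denote the complexity of the marked list by $z$, and call it the complexity of the test.
\begin{itemize}
\item[(I)] The pairs are $(U,v_1),\ldots,(U,v_\beta)$ for some $\beta\in[L]$. All states of $U$ have the same level $\ell\ge1$,
and they lie in at most $\beta$ blocks, with at most $2L/\beta$ of them in each block. The words $v_j\in[K]^*$ are read at level
$\ell$ and have length at most $\rho-t$, where $t$ is the maximum age in $U$. The marked list is $(v_1,\ldots,v_\beta)$, and
$z\ge1000\beta L$.
\item[(II)] The pairs are $(U_1,w^1),\ldots,(U_L,w^L)$. There are integers $0\le\ell'\le\ell\le L$ and not necessarily distinct
blocks $B_1,\ldots,B_L$ of levels at most $\ell$ such that each set $U_j$ can be ordered so that its $k$-th state belongs to
$B_k$ for all $k$. The words $w^j$ only contain letters of levels greater than $\ell'$. The marked list is
$\Lambda_\ell(\mathbf{w})$, we have $z\ge1000L^2$, and the list $\Lambda_{\ell'}(\mathbf{w})$ has complexity at most $2z$.
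\end{itemize}
Note that the set of all tests does not depend on the permutations or on $f$. A test is \emph{passed} if for each of its pairs
$(U,w)$, all states of $U$ survive $w$.

\begin{lemma}\label{lemma-random}
The permutations and $f$ can be chosen so that
\begin{itemize}
\item[(a)] no test is passed, and
\item[(b)] for every $\ell\in[L]$, no $L$ distinct states of levels less than $\ell$ all survive the same word of $\rho$ letters
of level $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose all the permutations and all the values of $f$ uniformly and independently at random. Given the permutations, consider
any set of $E$ steps. If $e_y$ of them start in the state $y$, then the probability that $f$ forbids none of them is
\begin{equation}\label{eq-survive}
\prod_y\Bigl(1-\frac{e_y}{K}\Bigr)\le\exp(-E/K).
\end{equation}

In (b), the first letter takes the $L$ states to $L$ distinct blocks, where they make $L(\rho-1)$ distinct steps. Hence (b) fails
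with probability at most
$$L\cdot D^{2L^2}\cdot K^\rho\cdot\exp\bigl(-L(\rho-1)/K\bigr).$$
Since $L/K\ge336\ln K$ and $L^2\ln D=O(K^2\log^3K)=o(\rho)$, this is less than $1/2$ for large $K$.

For (a), let us count the tests of a given complexity $z$. For type (I), there are at most $M$ choices of $\ell$ and $\beta$.
For each of them, there are at most $D^{2\beta L}$ choices of the blocks, at most $(\beta\rho DK)^L\le D^{2L}$ choices of $U$, and
by Lemma~\ref{lemma-count}, at most $M^{4(z+\beta)}$ choices of the words. We have
$D^{2\beta L+2L}\le M^{800\beta L}$ and $\beta L\le z/1000$, and thus there are at most $M^{5z}$ such tests.
For type (II), there are at most $M$ choices of $\ell'$ and $\ell$, at most $D^{2L^2}$ choices of the blocks, and at most
$D^{2L^2}$ choices of the sets $U_j$. By Observation~\ref{obs-count} applied to $\Lambda_{\ell'}$, there are at most
$M^{8z+5L^2}$ choices of the words. The product is at most $M^{8z+806L^2}\le M^{9z}$. Altogether, there are at most $M^{10z}$
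tests of complexity $z$.

Now fix a test of complexity $z$. For each of its pairs $(U,w)$ and each $y\in U$, read $w$ from $y$ in $\Aut_0$, stopping if a
forbidden letter is met. We perform these runs one after another, and reveal each value $\pi_{B,t,i}(a)$ when it is needed for
the first time. At most $L^3\rho<M$ values are revealed, and each of them is uniformly distributed over at least $D-M$
possibilities. A \emph{collision} occurs if the newly revealed step enters a state that is also entered by a previously revealed
step. Whatever happened before, this has probability at most $M/(D-M)\le2M/D$. Hence the probability that there are at least
$z/8$ collisions is at most
$$\binom{M}{\lceil z/8\rceil}\Bigl(\frac{2M}{D}\Bigr)^{\lceil z/8\rceil}\le\Bigl(\frac{2M^2}{D}\Bigr)^{z/8}\le M^{-24z}.$$

Fix permutations for which there are fewer than $z/8$ collisions. If one of the runs was stopped, then the test is not passed.
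Otherwise, we claim that the portions of the runs that read the marked segments satisfy the assumptions of
Lemma~\ref{lemma-tracks}.
\begin{itemize}
\item For type (I), the bound on the lengths of the words ensures that the runs consist of steps. By (A1), the $L$ runs on the
same word make distinct steps at each position. No run leaves its block, and so each state lies on at most
$\beta\cdot2L/\beta=2L$ tracks. All tracks start in the $L$ states of $U$.
\item For type (II), consider a non-empty part $w^j_k$ with $k>\ell$. Just before this part, the $L$ runs from $U_j$ are in
distinct states of levels less than $k$. Its first letter takes them to states of age one in $L$ distinct blocks of level $k$,
and its remaining at most $\rho-1$ letters are read by steps inside these blocks. Thus the tracks for the segment are disjoint,
and each state lies on at most one track for each $j\in[L]$. All tracks start in states of age one, which are not entered by any
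step.
\end{itemize}
Every state entered by two distinct used steps accounts for a collision. Hence, for both types, the number $J$ of junctions is at
most $z/8+L\le z/4$. By Lemma~\ref{lemma-tracks}, the runs make at least $Lz-2LJ\ge Lz/2$ distinct steps.
By (\ref{eq-survive}), the test is passed with probability at most $\exp(-Lz/(2K))\le M^{-24z}$.

We conclude that (a) fails with probability at most $\sum_{z\ge1}M^{10z}\cdot2M^{-24z}<1/2$. Therefore, (a) and (b) both hold
with positive probability.
\end{proof}

\section{The dimension of the automaton}\label{sec-dim}

Fix the automaton $\Aut$ given by Lemma~\ref{lemma-random}, and let $m=\lceil\log_2M\rceil$. We show that requiring $mL$ states
to survive leaves only $M^{O(L)}$ possibilities for the relevant portion of a word. We start with the letters of their own level.

\begin{lemma}\label{lemma-same}
Let $S$ be a set of $mL$ states of the same level $\ell\ge1$, and let $t$ be their maximum age. At most $M^{5000L}$ words
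$v\in[K]^*$ of length at most $\rho-t$, read at level $\ell$, are survived by all states of $S$.
\end{lemma}
\begin{proof}
Let $k_1\ge k_2\ge\cdots$ be the sizes of the non-empty intersections of $S$ with the blocks. We claim that $\beta k_\beta\ge L$
for some $\beta\le L$. Otherwise, $S$ intersects fewer than $L$ blocks and
$$|S|<\sum_{\beta=1}^L\frac{L}{\beta}\le L(1+\ln L)\le mL,$$
a contradiction. Hence we can select a set $U\subseteq S$ of size $L$ from $\beta$ blocks, taking at most
$\lceil L/\beta\rceil\le2L/\beta$ states from each of them.

Let $Q$ be the number of words in question. Any list of $\beta$ of them has complexity less than $1000\beta L$, as otherwise it
would form a passed test of type (I) together with $U$. By Lemma~\ref{lemma-count}, we have
$Q^\beta\le M^{4(1000\beta L+\beta)}$, and the claim follows.
\end{proof}

The letters of higher levels need more care. The beginning of a word may steer the states of low levels to positions from which
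the rest of the word is easy to survive. We deal with this by splitting the states into $m$ batches, and finding a batch for which
the portion of the word that can do the steering is not too complex. The \emph{$\ell$-tail} of a sorted word $w$ is
$(w_{\ell+1},\ldots,w_L)$.

\begin{lemma}\label{lemma-higher}
Let $S$ be a set of $mL$ states, and let $\ell$ be their maximum level. The sorted words survived by all states of $S$ have at
most $M^{5000L}$ distinct $\ell$-tails.
\end{lemma}
\begin{proof}
Let $w$ be such a word, and let $k>\ell$. The parts of $w$ preceding $w_k$ take $S$ to $mL$ distinct states of levels less than
$k$, and thus $|w_k|<\rho$ by Lemma~\ref{lemma-random}(b). By Observation~\ref{obs-sorted}, each of the tails in question is
therefore the $\ell$-tail of a short word survived by all states of $S$.

Suppose that there are more than $M^{5000L}$ tails, and so more than $M^{5000L^2}$ tuples of $L$ tails. By
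Observation~\ref{obs-count}, there exists a tuple $\mathbf{w}=(w^1,\ldots,w^L)$ of short words survived by all states of $S$ such
that $\Lambda_\ell(\mathbf{w})$ has complexity at least $1000L^2$.

Order $S$ by non-decreasing level and split it into consecutive batches $S_1,\ldots,S_m$ of size $L$. Let $\ell_0=0$, and for
$i\in[m]$, let $\ell_i$ be the maximum level in $S_i$. Thus $\ell_m=\ell$, and the levels of the states of $S_i$ are between
$\ell_{i-1}$ and $\ell_i$. For $0\le i\le m$, let $z_i$ be the complexity of $\Lambda_{\ell_i}(\mathbf{w})$. Since $z_0<M\le2^m$
and $z_m\ge1$, there exists $i\in[m]$ with $z_{i-1}\le2z_i$. Choose the largest such $i$. Then $z_i\ge z_m\ge1000L^2$.

For $j\in[L]$, let $U_j$ be the set of states reached from $S_i$ by reading the parts of $w^j$ of levels at most $\ell_{i-1}$,
and let $\bar w^j$ be the rest of $w^j$. By (A1), $|U_j|=L$. No state of $S_i$ leaves its block while these parts are read, since
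its level is at least $\ell_{i-1}$. Hence the pairs $(U_1,\bar w^1),\ldots,(U_L,\bar w^L)$ form a test of type (II), with the two
integers being $\ell_{i-1}$ and $\ell_i$. This test is passed, which contradicts Lemma~\ref{lemma-random}(a).
\end{proof}

\begin{lemma}\label{lemma-dim}
The automaton $\Aut$ has dimension at most $2mL+10000L\log_2M+K$, which is $O(K\log^2K)$.
\end{lemma}
\begin{proof}
Let $S$ be a set of states shattered by $\{Y_w:w\in\Sigma^*\}$. We can assume that $|S|>2mL$. Let $S_0$ consist of $mL$ states of
$S$ of the smallest levels, and let $\ell\ge1$ be the maximum level in $S_0$. Among the states of level $\ell$ in
$S\setminus S_0$, let $S_1$ consist of $mL$ states of the smallest ages, or of all of them if there are fewer. Let
$S'=S\setminus(S_0\cup S_1)$.

Since $S$ is shattered, Observation~\ref{obs-sorted} implies that every subset of $S'$ is equal to $Y_w\cap S'$ for some sorted
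word $w$ survived by all states of $S_0\cup S_1$. By Lemma~\ref{lemma-higher} applied to $S_0$, these words have at most
$M^{5000L}$ distinct $\ell$-tails. The letters of levels less than $\ell$ are loops at all states of $S_1\cup S'$. If $S'$
contains no state of level $\ell$, then $Y_w\cap S'$ is determined by the $\ell$-tail of $w$, and so
$2^{|S'|}\le M^{5000L}$.

Otherwise, $|S_1|=mL$. Let $t$ be the maximum age in $S_1$, and write $w_\ell=vv'$, where $|v|=\min(|w_\ell|,\rho-t)$.
By Lemma~\ref{lemma-same} applied to $S_1$, there are at most $M^{5000L}$ possibilities for $v$. Each state of level $\ell$ in $S'$
has age at least $t$. So if $v'$ is non-empty and the state survives $v$, then it is settled after reading $v$. It then survives
$v'$ exactly when its forbidden letter does not occur in $v'$, and in this case $v'$ does not change it. The states of $S'$ of
levels greater than $\ell$ are not affected by $w_\ell$ at all. Therefore, $Y_w\cap S'$ is determined by $v$, the set of letters
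occurring in $v'$, and the $\ell$-tail of $w$. This gives
$$2^{|S'|}\le M^{5000L}\cdot2^K\cdot M^{5000L}.$$
In both cases, the bound follows from $|S|\le2mL+|S'|$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Observation~\ref{obs-adm} and Lemma~\ref{lemma-dim}, for every sufficiently large $K$ there exists an $L\rho$-admissible
automaton of dimension $O(K\log^2K)$ over an alphabet of size $\tau=KL\ge336K^2\ln K$. Since $L\rho<K^7$,
Theorem~\ref{thm-transfer} gives a concept class $\CC$ with a $\tau$-certificate and with $\VC(\CC)\le AK\ln^2K$, where $A\ge1$ is
an absolute constant. Given a large integer $d$, take $K=\lfloor d/(A\ln^2d)\rfloor$. Then $\VC(\CC)\le d$ and
$\tau=\Omega(d^2/\log^3d)$. By Lemma~\ref{lemma-cert}, we have $\TDmin(\CC)\ge\tau$ and $\NCTD(\CC)\ge\tau/2$.
\end{proof}

\section{Conclusions}

Over the concept classes of VC-dimension at most $d$, the maximum of each of the following quantities lies between
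$\Omega(d^2/\log^3d)$ and $O(d^2)$:
\begin{itemize}
\item the size $\TDmin$ of a smallest teaching set,
\item the recursive teaching dimension,
\item the non-clashing teaching dimension, and
\item the minimum order of a fractional non-clashing map.
\end{itemize}
Our argument does not close the remaining gap. We lose logarithmic factors in the union bounds of Lemma~\ref{lemma-random} and in
the splitting arguments of Section~\ref{sec-dim}.

\begin{problem}
Do there exist concept classes of VC-dimension $d$ and recursive teaching dimension $\Omega(d^2)$? Can their non-clashing teaching
dimension be $\Omega(d^2)$ as well?
\end{problem}

The classes we construct are very large, since we apply Theorem~\ref{thm-otto} with $N$ exponential in $d$. On the other hand, a
halving argument gives $\RTD(\CC)\le\log_2|\CC|$, and so any superlinear example has a superexponential number of concepts.

\begin{problem}
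For a fixed $\varepsilon\in(0,1)$, how many concepts must a class of VC-dimension $d$ have if its recursive teaching dimension is
at least $d^{1+\varepsilon}$?
\end{problem}

Finally, our lower bound depends on the condition ($\star$), which general sample compression schemes need not satisfy. It
therefore does not decide whether such schemes of size linear in the VC-dimension always exist.

\end{document}
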